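\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmI}{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\gv}{gv}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bir}{Bir}
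\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The bicanonical map in maximal Albanese dimension]
{The Bicanonical Map of Varieties of Maximal Albanese Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a variety of general type and maximal Albanese dimension has non-birational
bicanonical map if, and only if, it is fibred by varieties of holomorphic Euler characteristic one
whose bicanonical map factors through an involution inducing $-1$ on their Albanese variety. When
the generic vanishing index is positive, this happens exactly when the variety is birational to a
product with a theta divisor, as conjectured by Barja, Lahoz, Naranjo and Pareschi.
\end{abstract}

\maketitle

\section{Introduction}
A smooth complex projective variety $X$ is of general type when one of its pluricanonical maps
$\varphi_m$ is birational onto its image, and a basic problem is to decide which ones are. For
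curves of genus $g\geq2$ and $m\geq 2$, the only failure is $m=g=2$. Varieties of \emph{maximal
Albanese dimension} (m.A.d.), that is, those whose Albanese map is generically finite onto its
image, behave like curves for $m=3$.

\begin{thmI}[Chen--Hacon \cite{CH2}, Jiang--Lahoz--Tirabassi \cite{JLT}]
The tricanonical map of a m.A.d.\ variety of general type is birational.
\end{thmI}

The bicanonical map is more delicate, because its failure to be birational passes from the fibres
of a fibration to the total space. Irregular surfaces were studied in \cite{CCM,CM}. In higher
dimension the known results are expressed through the loci
$V^i(\omega_X)=\{\alpha\in\Pic^0X\mid h^i(\omega_X\otimes\alpha)>0\}$ and the generic vanishing
index of Pareschi--Popa,
\[
\gv(\omega_X)=\min_{i>0}\{\codim V^i(\omega_X)-i\},
\]
which is non-negative for m.A.d.\ varieties. Suppose that $\varphi_2$ is not birational. Barja,
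Lahoz, Naranjo and Pareschi \cite{BLNP} proved that if $q(X)>\dim X$ and $X$ is \emph{primitive}
(the $V^i(\omega_X)$ are finite for $i>0$), then $X$ is birational to a theta divisor. Zhang
\cite{Zh} proved that $\chi(\omega_X)=1$ if $q(X)=\dim X$ and $\Alb X$ is simple. Without
primitivity there is the following result.

\begin{thmI}[Lahoz \cite{La}]
If $\gv(\omega_X)\geq2$, then $|2K_X+\alpha|$ is birational for all $\alpha\in\Pic^0X$.
\end{thmI}

This leaves open the indices $1$ and $0$. Index $0$ includes all generically finite covers of
abelian varieties. It also includes the varieties of general type with $\chi(\omega_X)=0$ found by
Ein--Lazarsfeld \cite{EL}, for which the general system $|K_X+\alpha|$, the main tool of
\cite{BLNP,La,Zh}, is empty. We give a necessary and sufficient condition that covers all cases.

We say that a m.A.d.\ variety $Z$ of general type and positive dimension is \emph{of genus two
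type} if $\chi(\omega_Z)=1$ and $Z$ has a birational involution that acts as $-1$ on $\Pic^0Z$ and
trivially on $H^0(2K_Z)$. Examples are curves of genus $2$, smooth models of irreducible theta
divisors in dimension at least $2$, and double covers of principally polarized abelian varieties
branched along a smooth member of $|2\Theta|$.

\begin{thmA}\label{A}
Let $X$ be a m.A.d.\ variety of general type. Its bicanonical map is generically finite. It is not
birational if, and only if, a birational model of $X$ has a fibration, possibly over a point, whose
general fibre $Z$ is of genus two type. The fibration can be chosen so that either
\begin{enumerate}
\item $Z$ is birational to a theta divisor, or
\item there is a generically finite surjection $a\colon Z\to A$ onto an abelian variety with
$a_*\omega_Z=\O_A\oplus\F$ and $\F$ an M-regular sheaf.
\end{enumerate}
\end{thmA}

For positive index the description is explicit and holds for all twists.

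\begin{thmA}\label{B}
Let $X$ be an irregular variety with $\gv(\omega_X)\geq1$, and let $\alpha\in\Pic^0X$. Then
$|2K_X+\alpha|$ is not birational if, and only if, $X$ is birational to a product $\Theta\times Y$
and $\alpha$ is pulled back from $Y$. Here $\Theta$ is the theta divisor of an indecomposable
principally polarized abelian variety of dimension at least $2$, and $Y$ may be a point. In this
case $\gv(\omega_X)=1$ and $\gv(\omega_Y)\geq1$.
\end{thmA}

Theorem \ref{B} contains Lahoz's theorem and proves the product structure conjectured in the
introduction of \cite{BLNP}. It is also conjectured there that a non-primitive variety with
non-birational bicanonical map is fibred by primitive varieties with the same property. Example
\ref{ex} shows that this cannot hold literally, and Theorem \ref{A} replaces it. We do not list the
varieties in case (b), and we do not treat twisted systems when $\gv(\omega_X)=0$.

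The proof has two parts. First we show that a non-birational bicanonical map factors through an
involution (Theorem \ref{thm:inv}). As in \cite{BLNP,La}, we use the divisor $D_x$ of twists
$\gamma$ for which $x$ is a base point of $|K_X+\gamma|$. As Zhang observed in his setting
\cite{Zh}, the bicanonical image of $x$ determines $D_x+(-1)^*D_x$, and the difficulty is that $D_x$
may be reducible. We control its components through the local structure of the Fourier--Mukai
transform. In the second part, logarithmic forms provide bicanonical sections that are odd for the
involution. Their vanishing forces certain fibrations to be isotrivial, which allows an induction.

\section{Generic vanishing and direct images}
We work over $\CC$ and pass freely to smooth birational models. Line bundles are often written
additively, and ``general'' means outside a countable union of proper subvarieties. We write $P$ for
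Poincar\'e bundles and $P_x$ for their restrictions. A subtorus $\hat B\subset\Pic^0X$ defines a
morphism $p\colon X\to B$ to its dual. A \emph{torsion coset} is a translate of a subtorus by a
torsion point. A sheaf on an abelian variety is \emph{M-regular} if its generic vanishing index is
at least $1$. The Fourier--Mukai transform is denoted by $R\Phi$.

\subsection{Known results}
\begin{thm}\label{thm:gv}
Let $p\colon X\to B$ be a morphism to an abelian variety, $\tau\in\Pic^0X$ a torsion point, and $\E$
a direct summand of some $R^ip_*(\omega_X\otimes\tau)$.
\begin{enumerate}
\item \cite{Ko} The sheaf $\E$ is torsion-free on $p(X)$, and $Rp_*(\omega_X\otimes\tau)$ is the sum
of its shifted cohomology sheaves. For a fibration $f\colon X\to Y$ of smooth varieties of relative
dimension $r$, we have $R^rf_*\omega_X=\omega_Y$.
\item \cite{CJ,PPS} The sheaf $\E$ is a direct sum of sheaves $\pi^*\F\otimes\tau'$, where
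$\pi\colon B\to B'$ is a quotient with connected kernel, $\F$ is M-regular and $\tau'$ is torsion.
\item \cite{GL,S,LPS} The loci $\{\gamma\mid h^j(\E\otimes\gamma)\geq m\}$ are finite unions of
torsion cosets. Near any $\gamma$, in linear coordinates, $R\Phi\E$ is represented by the linear
complex $H^\bullet(\E\otimes\gamma)\otimes\O$ given by cup product.
\item \cite{PP1,PP2} An M-regular sheaf $\F$ is continuously globally generated (CGG), that is,
generated by the sections of its general twists. The dual of $R\Phi\F$ is a torsion-free sheaf
$\widehat\F$ with fibres $H^0(\F\otimes\gamma)^\vee$, and
$\Hom(\F,\CC(z))=H^0(\widehat\F\otimes P_z)$.
\item \cite{CH1,CJ,PPS} If $X$ is m.A.d., then $V^0(\omega_X)=-V^0(\omega_X)$. If $X$ is also of
general type, the subtori underlying the components of $V^0(\omega_X)$ generate $\Pic^0X$.
\end{enumerate}
\end{thm}

In (b), the summands with $B'=B$ form the \emph{M-regular part} of $\E$, and the others are not
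CGG. Those with $B'=0$ are called \emph{flat}. If $a\colon X\to A$ is generically finite onto its
image and $a_*\omega_X$ is M-regular, then $a(X)$ is not invariant under a non-zero subtorus.
Otherwise the canonical sheaf of a resolution of $a(X)$ would give a summand pulled back from a
quotient.

\subsection{Top direct images}
\begin{deff}
A \emph{block} of $X$ is a pair $(\hat B,\tau)$, with $0\neq\hat B\subset\Pic^0X$ a subtorus and
$\tau\in\Pic^0X$ torsion, such that $\E=R^rp_*(\omega_X\otimes\tau)$ has $\chi(\E)>0$, where
$r=\dim X-\dim p(X)$. Its \emph{dimension} is $\dim p(X)$. It is \emph{proper} if $r>0$.
\end{deff}

Let $X\xrightarrow{f}Y\xrightarrow{b}B$ be a smooth model of the Stein factorization of $p$. For a
block, $\tau$ is trivial on the general fibre of $f$, so the \'etale cover defined by $\tau$ is
birationally the pull-back of a cyclic cover $Y'\to Y$. By Theorem \ref{thm:gv}(a), on a suitable
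model $\E=b_*\L$, where the line bundle $\L$ is an eigensheaf of the direct image of $\omega_{Y'}$.
Let $N\subset\Omega_X^{\dim Y}$ be the saturation of $f^*\omega_Y$. Pull-back of forms and generic
vanishing give
\begin{equation}\label{eq:N}
H^0(X,N+\tau+\gamma)=H^0(Y,\L+\gamma)\neq0\qquad\text{for all }\gamma\in\Pic^0Y.
\end{equation}
If $X$ is m.A.d., products of $r$ one-forms give non-zero sections of $K_X-N$.

\begin{lem}\label{lem:block}
\begin{enumerate}
\item A non-flat summand $\pi^*\F\otimes\tau'$ of $R^rp_*(\omega_X\otimes\tau)$ gives a block
$(\hat B',\tau-\tau')$ of dimension $\dim p(X)-\dim\ker\pi$.
\item If $(\hat B,\tau)$ is a block, then so is $(\hat B,-\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), $p(X)$ is invariant under $\ker\pi$, and $\F$ is a summand of the top direct image of
$\omega_X\otimes\tau\otimes\tau'^{-1}$ on $B'$. For (b), let the Galois group of $Y'\to Y$ act
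freely by translations on an elliptic curve $E$, and apply Theorem \ref{thm:gv}(e) to the diagonal
quotient of $Y'\times E$.
\end{proof}

For an ample class $L$ on $\hat C$, let $\delta_L$ be the ample rational class on $C$ with
$\phi_L^*\delta_L=L$. Note that $\delta_{tL}=\delta_L/t$.

\begin{lem}\label{lem:pseff}
Let $c\colon X\to C$ be a morphism. If $(M\boxtimes L)\otimes(c\times1)^*P$ is effective on
$X\times\hat C$, then $M-c^*\delta_L$ is pseudo-effective. Such an ample $L$ exists whenever
$M+c^*\gamma$ is effective for all $\gamma\in\hat C$.
\end{lem}
\begin{proof}
After an \'etale cover, $c=\phi_L\circ z$. On a general translate of the graph of $-z$ the divisor
has class $M+z^*L-2z^*L$. For the last assertion, twist the non-zero direct image of
$M\otimes(c\times1)^*P$ on $\hat C$ until it has a section.
\end{proof}

\section{Base divisors of continuous systems}\label{sec:base}
\subsection{Decomposition}
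Let $\L$ be a line bundle on $Y$, and $\hat B\subset\Pic^0Y$ a subtorus such that
$|\L+\gamma|\neq\emptyset$ for $\gamma\in\hat B$. The fixed divisors of the general systems
$|\L+\gamma|$ sweep out a divisor in $Y\times\hat B$. Its irreducible components $\Y_j$ that
dominate $Y$ will be called \emph{families}. Their fibres $F_{j,\gamma}\subset Y$ and
$D_{j,x}\subset\hat B$ satisfy
\[
F_{j,\gamma}\sim\Lambda_j+g_j(\gamma),\qquad D_{j,x}\sim L_j+g_j^*P_x
\]
for some homomorphisms $g_j\colon\hat B\to\Pic^0Y$. For general $x$, the components of $D_{j,x}$ are
conjugate under monodromy. So they have the same numerical class, and the same multiplicity along
each torsion coset. The next lemma is a variant of \cite[Lem.~5.1]{BLNP}.

\begin{lem}\label{lem:idem}
Suppose that $g_j(\hat B)\subset\hat B$ for all $j$. Then the $g_j$ are orthogonal idempotents, each
family has multiplicity one in the fixed divisor, and $D_{j,x}$ is the pull-back by $g_j$ of an
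ample divisor on $g_j(\hat B)$. In particular, the components of $D_{j,x}$ and $D_{l,x}$ are
numerically distinct for $j\neq l$.
\end{lem}
\begin{proof}
Take $\gamma_2$ general and $\gamma_1$ close to it, and put
$\gamma_3=\gamma_2+g_j(\gamma_1-\gamma_2)$. The inclusion
$F_{j,\gamma_1}+|\L+\gamma_2-F_{j,\gamma_2}|\subset|\L+\gamma_3|$ is an equality by dimension.
Comparing fixed divisors, $\Y_j$ has multiplicity one, $F_{j,\gamma_3}=F_{j,\gamma_1}$, and
$F_{l,\gamma_3}=F_{l,\gamma_2}$ for $l\neq j$. Hence $g_j^2=g_j$, $g_lg_j=0$, and $F_{j,\gamma}$
depends only on $g_j(\gamma)$. So the translations preserving $\Y_j$ are exactly those in
$\ker g_j$.
\end{proof}

\subsection{Local structure of the Fourier--Mukai transform}
For the rest of this section, $c\colon Z\to C$ is a morphism to an abelian variety, generically
finite onto its image. The line bundle $\L$ is an eigensheaf of the direct image of $\omega_{Z'}$,
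for a possibly trivial cyclic cover $Z'\to Z$. A torsion coset $T=\tau+\hat B_T\subset\hat C$ gives
a morphism $p_T\colon Z\to B_T$.

We call $T$ \emph{split} if $\dim T>0$ and, for general $\gamma\in T$, the system $|\L+\gamma|$ has
a fixed divisor $F^T_\gamma\sim\Lambda+\gamma$ with $\Lambda$ independent of $\gamma$. We discard
the components of $F^T_\gamma$ that do not move with $\gamma$. Then
\[
H^0(\L+\gamma)=U_T\cdot F^T_\gamma,\qquad U_T=H^0(\L-\Lambda).
\]
These divisors form a divisor $\Y^T\subset Z\times T$ of class $(\Lambda\boxtimes L)\otimes P$. Let
$\mu(\gamma)$ be its multiplicity along $Z\times\{\gamma\}$. The set $W_T=\{\mu>0\}$ has codimension
at least $2$ in $T$. Let $\F$ be the M-regular part of $p_{T*}(\L+\tau)$, whose twists we index by
$T$, and put $u=\dim U_T$.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item For every $\gamma\in T$, the space $H^0(\F\otimes\gamma)$ is spanned by the products of $U_T$
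with the leading Taylor coefficients at $\gamma$ of the equation of $\Y^T$. Moreover
$u\,\mu(\gamma)=\sum_i(-1)^{i-1}i\,h^i(\F\otimes\gamma)$, so the loci $\{\mu\geq m\}$ are unions of
torsion cosets.
\item We have $\widehat\F\subset U_T^\vee\otimes L$, with equality outside $W_T$. At a general point
of a component $T'$ of $W_T$, we have $\widehat\F=U_T^\vee\otimes L\otimes\I_{T'}^\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
Multiplication by the equation of $\Y^T$ dualizes to a map $\widehat\F\to U_T^\vee\otimes L$ of
torsion-free sheaves of rank $u$. It is surjective outside $W_T$, so it is an isomorphism there.
Hence $R^0\Phi\F=U_T\otimes L^{-1}$.

By Theorem \ref{thm:gv}(c), near $\gamma$ the sheaf $\widehat\F$ comes from a graded module with a
linear resolution. The free module $R^0\Phi\F\subset H^0(\F\otimes\gamma)\otimes\O$ thus has a
homogeneous basis. Every minimal generator of it vanishes to order exactly $\mu=\mu(\gamma)$ along
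$Z\times\{\gamma\}$, so the basis has degree $\mu$. Its coefficients span $H^0(\F\otimes\gamma)$,
since otherwise a generator of $\widehat\F$ would be torsion. The higher cohomology of the linear
complex is supported in codimension at least $2$. Therefore
$\sum(-1)^ih^i(\F\otimes\gamma)t^i-ut^{-\mu}$ has a double zero at $t=1$, which proves (a).

The graded quotient $\O^u/\widehat\F$ has regularity at most $\mu-1$. At a general point of $T'$ it
is flat over $T'$. Its restriction to a transversal slice therefore has finite length and the same
regularity, so it vanishes in degree $\mu$. By Nakayama's lemma, the inclusion
$\widehat\F\subset\I_{T'}^\mu\O^u$ is an equality.
\end{proof}

Fix a component $T'$ of $W_T$, of codimension $e\geq2$, and a general $\gamma\in T'$. Let
$V'\subset V$ be the spaces of one-forms of $B_{T'}$ and $B_T$. Put $\Pi=\bigwedge^{e-1}(V/V')$ and
$s_\mu=\dim\Sym^\mu\CC^e$. The resolution of a power of the maximal ideal in $e$ variables gives
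\begin{equation}\label{eq:betti}
h^0(\F\otimes\gamma)=us_\mu,\qquad h^{e-1}(\F\otimes\gamma)=us_{\mu-1}.
\end{equation}
Since this resolution is $GL_e$-equivariant,
\begin{equation}\label{eq:cup}
H^0(\F\otimes\gamma)\otimes\overline\Pi\to H^{e-1}(\F\otimes\gamma)\text{ is onto, and no
}0\neq\bar\vartheta\in\overline\Pi\text{ acts as zero.}
\end{equation}
Fix an invariant K\"ahler class on $Z'$. Hard Lefschetz identifies the span of
$H^0(\L+\gamma)\cdot\overline\Pi$ with a space $\Xi_\gamma$ of holomorphic $\gamma$-twisted forms on
$Z'$, of degree $\dim Z-e+1$. Wedge product with $\vartheta$ is adjoint to cup product with
$\bar\vartheta$. Cohomology has locally constant dimension along $T'$ near $\gamma$, so
$\overline{V'}$ acts trivially and $V'\wedge\Xi_\gamma=0$.

We shall use the following remark several times. If a non-zero constant $(e-1)$-form vanishes on a
hypersurface of an $e$-dimensional abelian variety, then the hypersurface is invariant under a
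non-zero subtorus. In a family of such hypersurfaces the subtorus, and hence the form, can be taken
to be the same for all general members.

\begin{lem}\label{lem:mu1}
Let $Z\dashrightarrow S$ be a dominant map through which $p_{T'}$ factors, whose general fibre has
image of dimension less than $e$ in $B_T$. If $\Xi_\gamma$ has zero wedge product with the rational
one-forms of $S$, then $\mu=1$.
\end{lem}
\begin{proof}
We claim that $\Xi_\gamma\otimes\Pi\to H^0(\L+\gamma)$ is injective. Each $\xi\in\Xi_\gamma$ is the
product of a top form on $S$ and a holomorphic twisted form $\xi'$ on a general fibre $Z'_s$. The
image $R$ of $Z'_s$ in $B_T$ lies in a coset of $\ker(B_T\to B_{T'})$. If a non-zero
$\vartheta\in\Pi$ vanished on $R$, we could take it independent of $s$. Then
$\Xi_\gamma\wedge\vartheta=0$, against \eqref{eq:cup}. So $\dim R=e-1$, and a basis $\vartheta_i$ of
$\Pi$ remains linearly independent on $R$.

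Suppose that $\sum\xi_i\wedge\vartheta_i=0$. The $\xi_i'$ restrict to top forms on the fibres of
$Z'_s\to R$. As the $\xi'_i$ are closed, the classes of these restrictions are flat sections of a
local system. Applying flat functionals to the relation, we see that these classes vanish. So
$\xi_i\wedge\Pi=0$, and $\xi_i=0$ by adjointness and the Hodge--Riemann relations.

By the claim, the adjoint map $H^0(\L+\gamma)\to\Hom(\overline\Pi,\Xi_\gamma)$ is onto. Cup product
respects the decomposition of $Rp_{T*}(\L+\tau)$, so the corresponding map for the summand $\F$ is
onto. Thus $s_\mu\geq e\,s_{\mu-1}$, which forces $\mu=1$.
\end{proof}

We call $F^T$ \emph{vertical} if no component of $F^T_\gamma$ dominates $p_T(Z)$. This is automatic
for $T=\hat C$.

\begin{lem}\label{lem:vert}
If $F^T$ is vertical, $T'$ is split and $\mu\geq2$ along $T'$, then $F^{T'}$ is vertical.
\end{lem}
\begin{proof}
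For $v\in U_{T'}$ and $\vartheta\in\Pi$, let $\xi_\gamma\in\Xi_\gamma$ correspond to
$vF^{T'}_\gamma\cdot\bar\vartheta$. For a constant $(e-1)$-form $\vartheta'$ on $C$, write
$\xi_\gamma\wedge\vartheta'=\Psi(\gamma)F^{T'}_\gamma$. Then $\Psi$ is a holomorphic
$U_{T'}$-valued function on a Zariski open subset of $T'$. By harmonic theory, the $L^2$ norm of
$\Psi(\gamma)F^{T'}_\gamma$ is at most a constant times that of $vF^{T'}_\gamma$. So $\Psi$ is
locally bounded outside $W_{T'}$, which has codimension at least $2$. Hence $\Psi$ is constant.

It follows that $\xi_\gamma=\rho\,\xi_{\gamma'}$, where $\rho=F^{T'}_\gamma/F^{T'}_{\gamma'}$. Both
forms are closed, so $d\rho\wedge\Xi_{\gamma'}=0$. Take $\gamma-\gamma'$ torsion, so that a power
$\rho^m$ is a rational function. The divisor $F^{T'}_\gamma$ is contained in limits of the divisors
$F^T$, so $\rho^m$ is constant on the connected components of the general fibre of $p_T$. If it were
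not constant on those of $p_{T'}$, Lemma \ref{lem:mu1} applied to $(p_{T'},\rho^m)$ would give
$\mu=1$.
\end{proof}

\subsection{Isolated base points}
\begin{lem}\label{lem:abelian}
Suppose that $T$ is split, $p_T$ is surjective with connected fibres, $F^T$ is vertical, and $W_T$
is finite or empty. Suppose that the general fibre $D_{l,x}$ of one of the families in $\Y^T$ has
$k\geq2$ components. Then $k=\dim T=2$, and both components are translates of a theta divisor
passing through a point of $W_T$.
\end{lem}
\begin{proof}
The fibre $D_x$ of $\Y^T$ depends only on $z=p_T(x)$, and $L$ is ample by Lemma \ref{lem:idem}. By
Lemma \ref{lem:local}, $\widehat\F=U_T^\vee\otimes L\otimes\I$ with
$\I=\prod_w\mathfrak m_w^{\mu(w)}$. The sheaf $\F$ is generated by the spaces $U_TF^T_\gamma$, so
its rank is at most $u$. By Theorem \ref{thm:gv}(d), $D_z$ is then the only member of
$|L\otimes\I\otimes P_z|$ for general $z$.

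Let $R$ be the irreducible variety parametrizing the components of the $D_{l,z}$. If we replace
these $k$ components by $k$ general members of $R$, we obtain a member of some
$|L\otimes\I\otimes P_{z'}|$, which must be $D_{z'}$. So the class map sends $\Sym^kR$ birationally
onto the set of classes of the $D_{l,z}$, which is a translate of a subtorus. In particular $R$ is
m.A.d. Since $q(\Sym^kR)=q(R)$ and $h^{2,0}(\Sym^kR)=h^{2,0}(R)+\binom{q(R)}2$, we get
$h^{2,0}(R)=0$. Hence $R$ is a curve, of genus $k$.

The members of $R$ through a general $\gamma$ form a divisor $E_\gamma$ on $R$, and
$\gamma\mapsto[E_\gamma]$ maps $T$ onto a component of $\Pic R$. As $F_{l,\gamma}$ is fixed,
$h^0(E_\gamma)=1$, so $\deg E_\gamma=k$. The incidence divisor in $R\times T$ is therefore
$\{(r,\gamma)\mid h^0([E_\gamma]-r)>0\}$. So $W_T$ contains the preimage of the Brill--Noether locus
$W^1_k(R)$, which has codimension $2$. The assertions follow.
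\end{proof}

\begin{lem}\label{lem:finite}
Suppose that $\L=\omega_Z$, that $\hat C\subset\Pic^0Z$ is split, and that $c_*\omega_Z$ is the sum
of $\F$ and flat summands. If $W=W_{\hat C}$ is finite and non-empty, and $\mu(w)=\mu(-w)$ for all
$w$, then $\mu(w)\leq2$ for some $w\in W$.
\end{lem}
\begin{proof}
Assume that $\mu\geq3$ on $W$. Here $e=\dim C$. By \eqref{eq:betti},
$h^{e-1}(\omega_Z\otimes w)>1$, so $\dim Z=e$ and $c_*\omega_Z=\O_C\oplus\F$. Let $\tilde Z\to Z$ be
the \'etale cover defined by the group generated by $W$. Let $V_1$ be a space of one-forms on
$\tilde Z$ pulled back from a curve. Restricting a relation to the fibres over this curve, and using
the remark before Lemma \ref{lem:mu1}, we find that
\begin{equation}\label{eq:pencil}
V_1\otimes\Pi\to H^0(K_{\tilde Z})\text{ is injective, or }V_1\wedge\vartheta=0\text{ for some
}0\neq\vartheta\in\Pi.
\end{equation}

\emph{Suppose that $e\geq3$.} Consider the linear complex $H^\bullet(K_{\tilde Z})\otimes\O$ on the
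affine space $\overline V$. By Lemma \ref{lem:local}, its cohomology vanishes in degree $e-2$, has
finite length at least $2$ in degree $e-1$, and has length $1$ in degree $e$. Take
$\xi\in H^0(\Omega^1_{\tilde Z})\setminus V$, and add cup product with $\bar\xi$ to the
differential. The new complex is fibrewise exact in degree $e$. By the spectral sequence of the
filtration by polynomial degree, it has non-zero cohomology in degree $e-1$, and so does one of its
fibres. Dually, some form in $\xi+V$ has zero wedge product with a linearly independent one-form. By
the Castelnuovo--de Franchis theorem, it comes from a curve of genus at least $2$.

There are only finitely many such pencils, so $H^0(\Omega^1_{\tilde Z})=V+V_1$ with $V_1$ as above.
Now $\dim V_1\geq u\sum_Ws_{\mu(w)-1}$, whereas $V_1\wedge\Pi$ spans a space of dimension at most
$1+u\sum_Ws_{\mu(w)}$. Since $es_{\mu-1}\geq s_\mu+2$, the second alternative of \eqref{eq:pencil}
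holds. Then cup product with $\bar\vartheta$ has rank at most one on $H^0(K_{\tilde Z})$. But it is
non-zero for the summand $\O_C$ and, by \eqref{eq:cup}, for $\F$. This is a contradiction.

\emph{Suppose that $e=2$.} Then $\chi(\omega_Z)=u$ and $h^1(\F\otimes w)=u\mu(w)$. A surface of
general type satisfies $\chi\geq q-3$, with equality only if it is birational to a product of curves
of genera $2$ and $q-2$ \cite{Be}. Hence $0\notin W$, so $q(Z)=2$ and $p_g(Z)=u+1$.

If some $w\in W$ has order $2$, the associated double cover has $\chi=2u$ and $q=2+u\mu(w)$. So it
is birational to a product of curves of genera $2$ and $3$. The covering involution acts freely on
this product. It also preserves a non-zero one-form on each factor, and exactly two independent ones
in total. So it has fixed points on both factors, which is absurd.

Thus $w\neq-w$. Since $u\mu(-w)>p_g(Z)$, every form in $V_1=H^0(\Omega^1_Z\otimes w)$ has zero wedge
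product with a non-zero form in $H^0(\Omega^1_Z\otimes w^{-1})$. As before, $V_1$ comes from a single
pencil of $\tilde Z$. But $V_1\otimes\Pi$ has dimension $2u\mu>u(\mu+1)=h^0(K_Z+w)$, so
\eqref{eq:pencil} contradicts \eqref{eq:cup}.
\end{proof}

\section{The bicanonical involution}\label{sec:inv}
\begin{thm}\label{thm:inv}
The bicanonical map of a m.A.d.\ variety $X$ of general type is generically finite. If it is not
birational, then it factors through a non-trivial birational involution of $X$.
\end{thm}

We prove the theorem in the course of this section. Let $M$ be the moving part of $|2K_X|$, on a
model where it is base point free. For each component $T$ of $V^0(\omega_X)$, take an irreducible
family of divisors in $|K_X+\gamma|$, $\gamma\in T$, and remove their common part. Since
$K_X-\gamma$ is effective, the remaining divisors lie in members of $|M|$. By Lemma \ref{lem:pseff}
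and Theorem \ref{thm:gv}(e), $M$ is big. So $\varphi_2$ is generically finite.

Suppose that $\varphi_2$ is not birational. Choose a maximal proper subfield $\CC(\bar X)$ of
$\CC(X)$ containing the function field of $\varphi_2(X)$. Let $\Omega$ be a general fibre of
$\pi\colon X\to\bar X$. By maximality,
\begin{equation}\label{eq:prim}
\text{every rational map on }X\text{ is constant or injective on }\Omega.
\end{equation}
We assume that $|\Omega|\geq3$ and derive a contradiction. Put $\hat P=\pi^*\Pic^0\bar X$, and let
$\varpi=\pi^*\pi_*/|\Omega|$ be the rational projector of $\Pic^0X$ onto $\hat P$.

\subsection{Choice of a block}\label{sub:choice}
\begin{lem}\label{lem:active}
We have $\hat P\neq\Pic^0X$.
\end{lem}
\begin{proof}
Otherwise some morphism $a\colon X\to A$, generically finite onto its image, factors through
$\bar X$. Take $0\neq\theta\in H^0(K_X)$ pulled back from $A$. Let $M_0\in|M|$ correspond to
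$\theta^2$. On suitable models it has normal crossings and is the pull-back of a divisor on
$\bar X$, with local equation $h$. Put $\mathcal M=\omega_X(\lceil M_0/2\rceil)$.

The sheaf $\pi_*\mathcal M$ consists of the forms $\Phi$ for which $|\Phi|^2|h|$ is locally
integrable. So it is stable under the trace, and its trace-free part is a non-zero direct summand.
By Kawamata--Viehweg vanishing, all $\Pic^0A$-twists of the direct image of this summand on $A$ have
vanishing higher cohomology. Hence there is a non-zero trace-free $\Phi\in H^0(\mathcal M)$. But
$\theta\Phi\in H^0(2K_X)$, so $\Phi/\theta\in\CC(\bar X)$, which is a contradiction.
\end{proof}

By Theorem \ref{thm:gv}(e) and Lemma \ref{lem:block}, there is a block $(\hat B,\tau)$ with
$\hat B\not\subset\hat P$. Choose one of minimal dimension, and enlarge $\hat B$ to $\Pic^0Y$. If
$\chi(\omega_Y)>0$, take $\tau=0$. We regard objects defined on $Y$ as objects on $X$.

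Apply Lemma \ref{lem:idem} to $\L$, and put $D_x=\sum D_{j,x}$ and $g_0=1-\sum g_j$. Denote by
primes the corresponding objects for the block $(\hat B,-\tau)$. Write $\iota$ for $-1$ on $\hat B$.
By \eqref{eq:N}, the products $H^0(\L+\gamma)\cdot H^0(\L'-\gamma)$, multiplied by a fixed section
of $2(K_X-N)$, are bicanonical sections. So for $x,y\in\Omega$ the evaluations on $H^0(\L+\gamma)$
satisfy
\begin{equation}\label{eq:lambda}
\mathrm{ev}_y=\lambda(\gamma)\,\mathrm{ev}_x,\qquad\text{with }\lambda(\gamma)\lambda'(-\gamma)
\text{ constant.}
\end{equation}
Here $\lambda$ is a meromorphic section of $P_y-P_x$, with divisor $D_y-D_x$. It follows that
$g_0(\hat B)\subset\hat P$, and that $D_x+\iota D'_x$ is constant on $\Omega$.

Call $j$ \emph{active} if $D_{j,x}$ is not constant on $\Omega$. If $j$ is not active, then
$g_j(\hat B)\subset\hat P$. If $j$ is active, some component of $D_{j,y}$ lies in $\iota D'_x$. By
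Lemma \ref{lem:idem} it belongs to a uniquely determined family, which we also label $j$, and
$\ker g_j=\ker g'_j$. Let $k_j$ and $k'_j$ be the numbers of components of $D_{j,x}$ and $D'_{j,x}$.
Since the components within a family are conjugate, $D_{j,x}+\iota D'_{j,x}$ is reduced and
\begin{equation}\label{eq:average}
\sum_{y\in\Omega}D_{j,y}=t_j|\Omega|\,(D_{j,x}+\iota D'_{j,x}),\qquad t_j=\frac{k_j}{k_j+k'_j}.
\end{equation}
Taking classes gives $\varpi g_j=t_j(g_j-g'_j)$, so $\varpi$ preserves $\hat B$. The idempotents
$g_j$ and $g'_j$ have the same rank, so $\varpi g_j$ has trace zero. Therefore $\varpi(\hat B)$,
which is the identity component of $\hat P\cap\hat B$, is the sum of the images of $g_0$ and of the
non-active $g_j$. In particular, there is an active index.

\subsection{Restriction to a fibre}\label{sub:fibre}
Fix an active $j$. Replacing $\tau$ by $-\tau$ if necessary, assume that $t_j\geq1/2$. Write
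$B=C\times C'$, where $\hat C=g_j(\hat B)$ and $\hat C'=\ker g_j$. Let $Z$ be a connected component
of a general fibre of $Y\to C'$ over its image, with its map $c\colon Z\to C$. We regard $\Y_j$ as a
divisor on $Y\times\hat C$. We know that
\begin{equation}\label{eq:passive}
\varpi(\hat B)\text{ restricts trivially to }Z.
\end{equation}

\begin{lem}\label{lem:fibre}
The sheaf $c_*\L|_Z$ is the sum of an M-regular sheaf and flat summands. The coset $\hat C$ is split
for $\L|_Z$, and $\Y^{\hat C}=\Y_j|_{Z\times\hat C}$.
\end{lem}
\begin{proof}
Let $\F^+$ be the M-regular part of $b_*\L$. Its restriction to a coset of $C$ is CGG. By minimality
and Lemma \ref{lem:block}, the other summands of $b_*\L$ come from subtori of $\hat P$, so they
restrict to flat sheaves. The first assertion follows from Theorem \ref{thm:gv}(b).

For $\gamma$ in a dense open set $\mathcal U\subset\hat C$, the higher direct images of
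$\F^+\otimes\gamma$ on $C'$ vanish, by torsion-freeness and generic vanishing on the fibres. After
shrinking $\mathcal U$, the direct image is M-regular, hence CGG. So $H^0(Z,\L+\gamma)$ is spanned
by restrictions of sections of $\L+\gamma+\beta$, with $\beta\in\hat C'$ general. These sections
vanish on $F_{j,\gamma}$. Thus $F_{j,\gamma}$ does not contain $Z$, and it cuts out a fixed divisor
on $Z$. Finally, every component of $D_{j,x}$ moves with $x\in Y$, so it meets $\mathcal U$. Hence it
also moves with $x\in Z$.
\end{proof}

The map $\hat C\to\Pic^0Z$ has finite kernel, and this kernel preserves the divisors $D_{j,x}$.
Until the end of this subsection we replace $\hat C$ by its image. By Lemma \ref{lem:local}(a) and
the countability of torsion cosets, $\Y_j$ has the same multiplicity along $Z\times\{\gamma\}$ as
along $Y\times\{\gamma\}$, for every $\gamma$.

\begin{lem}\label{lem:allsplit}
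Every torsion coset $T\subset\hat C$ of positive dimension is split. The fibres $D^T_x$ of $\Y^T$
depend rationally on $x\in Y$. Each component of $D^T_x$ lies in $D^T_y$ for at least half of the
points $y\in\Omega$.
\end{lem}
\begin{proof}
Let $Q_x$ be the leading form of the equation of $D_{j,x}$ along $T$. Define $D^T_x\subset T$ as the
divisor along which $Q_x$ vanishes identically, minus the components independent of $x\in Y$. By the
equality of multiplicities above, all its components move with $x\in Z$.

The coefficients of $Q$, multiplied by a residual section, are sections of twists of $\L$. So $Q_y$
and $Q_x$ are proportional for $x,y\in\Omega$, as in \eqref{eq:lambda}, and
$D^T_y-D^T_x\sim(P_y-P_x)|_T$. Hence the class of the corresponding divisor $F^T_\gamma\subset Y$ is
$\gamma$ plus a constant, modulo $\varpi(\hat B)$. By \eqref{eq:passive} and Lemma
\ref{lem:local}(a), $T$ is split.

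Leading forms are multiplicative, so each component of $D^T_x$ arises from some component of
$D_{j,x}$. The last assertion now follows from \eqref{eq:average}.
\end{proof}

\begin{lem}\label{lem:count}
Let $S(x)$ be a set of $k\leq2$ divisors that depends rationally on $x$ and is not constant on
$\Omega$. Suppose that each element of $S(x)$ lies in $S(y)$ for at least half of the $y\in\Omega$.
Then $k=2$, $|\Omega|=3$, and the $S(y)$ are the three pairs in a set with three elements.
\end{lem}
\begin{proof}
The sets $S(y)$ are distinct by \eqref{eq:prim}, and their union has at most $2k$ elements. As
$|\Omega|\geq3$, we get $k=2$. If the union has four elements, the $S(y)$ are the edges of a regular
graph on four vertices, so the complement of an edge is an edge. The unordered pair formed by $S(x)$
and its complement then contradicts \eqref{eq:prim}.
\end{proof}

\begin{prop}\label{prop:novert}
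There is no torsion coset $T\subset\hat C$ of positive dimension such that $F^T$ is vertical and
$p_T$ is surjective with connected fibres.
\end{prop}
\begin{proof}
Take a minimal such $T$, and a family in $\Y^T$. Let $S(x)$ be the set of components of its fibre.
By Lemma \ref{lem:idem}, these are the components of $D^T_x$ in a given numerical class, so $S(x)$
is defined for general $x\in Y$. The class of their sum is not constant on $Z$. By
\eqref{eq:passive}, the sum of these classes over $\Omega$ is constant on $Z$. Hence $S$ is not
constant on $\Omega$, and $|S(x)|\geq2$ by Lemma \ref{lem:count}.

This holds for every family, so $\mu\geq2$ on $W_T$. By Lemma \ref{lem:vert} and minimality, $W_T$
has no component of positive dimension. By Lemmas \ref{lem:abelian} and \ref{lem:count}, $T$ is a
surface and $S(x)=\{d_1,d_2\}$, while the other two sets are $\{d_1,d_3\}$ and $\{d_2,d_3\}$. The
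$d_i$ are translates of a theta divisor through a fixed torsion point, so $[d_3]$ moves in a curve.
As $x$ varies in $Z$, the class $[d_1+d_2]$ sweeps out a surface, while $2[d_1+d_2+d_3]$ is constant.
This is impossible.
\end{proof}

\begin{prop}\label{prop:Wempty}
We have $\chi(\omega_Y)>0$, so that $\L=\omega_Y$. Moreover $W_{\hat C}=\emptyset$.
\end{prop}
\begin{proof}
If $\chi(\omega_Y)=0$, minimality and \eqref{eq:passive} show that all summands of $c_*\omega_Z$ are
flat. Each of them contributes to the top cohomology of a twist of $\omega_Z$, and
$\hat C\subset\Pic^0Z$. So there is only one, and $c$ is birational. This contradicts Proposition
\ref{prop:novert}.

Hence $\tau=0$, $D'=D$ and $t_j=1/2$. By Lemma \ref{lem:count}, $D_{j,x}$ has at least three
components, and these are conjugate to those of $\iota D_{j,x}$. So $\mu(w)=\mu(-w)\geq3$ on
$W_{\hat C}$. Suppose that $W_{\hat C}\neq\emptyset$. By Lemma \ref{lem:finite} it has a component
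$T$ of positive dimension, and $F^T$ is vertical by Lemma \ref{lem:vert}.

By \eqref{eq:betti} and generic vanishing, $p_T$ has fibres of positive dimension. So the Stein
factorization of $Y$ over the quotient of $B$ defined by $T$ and $\hat C'$ has smaller dimension
than $Y$. By minimality, all summands of the direct image of its canonical sheaf come from subtori
of $\hat P$. As in the first paragraph, the Stein factorization of $p_T$ is then birational to $B_T$.
This again contradicts Proposition \ref{prop:novert}.
\end{proof}

\subsection{A numerical contradiction}
We now let $j$ run over the active indices, and return to $\hat C_j=g_j(\hat B)$. Write
$c_j\colon Y\to C_j$ for the projection, $n_j=\dim C_j$ and $\delta_j=\delta_{L_j}$. We use the same
symbol for $c_j^*\delta_j$.

Let $Z_j$ be the fibre considered above. By Proposition \ref{prop:Wempty} and Lemma \ref{lem:local},
the M-regular part $\F$ of $c_{j*}\omega_{Z_j}$ has $\widehat\F=L_j^{\oplus u}$. So $\F$ is a vector
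bundle with $c_1(\F)=\operatorname{rk}(\F)\,\delta_j$ \cite[Prop.~3.11]{M}. Thus $Z_j$ maps onto
$C_j$, and $\O_{C_j}$ is one of the flat summands. Since $c_{j*}K_{Z_j}=2c_1(c_{j*}\omega_{Z_j})$,
\begin{equation}\label{eq:upper}
K_{Z_j}\cdot\delta_j^{n_j-1}<2\,\delta_j^{n_j}\qquad\text{on }Z_j.
\end{equation}

Take an irreducible family of pairs $x\neq y$ in the fibres $\Omega$. Let $\Gamma$ be a resolution
of its image in $Y\times Y$, with projections $p_1$ and $p_2$. By \eqref{eq:average} we can write
\[
D_{j,x}=E_j+E'_j,\qquad D_{j,y}=E_j+\iota E'_j.
\]
In particular $p_1$ and $p_2$ are generically finite, and we may assume that
$\deg p_2\geq\deg p_1$. Both $E_j$ and $E'_j$ are non-zero, by \eqref{eq:prim} applied to $D_{j,x}$
and to the pair $\{D_{j,x},\iota D_{j,x}\}$. Their numerical classes are $\frac{1\pm m_j}2L_j$ with
$|m_j|<1$. Put $x_j=c_jp_1$ and $y_j=c_jp_2$. Up to translation, the linear equivalence classes of
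$E_j$ and $E'_j$ are given by the maps $(x_j\pm y_j)/2$. The divisors $F_{j,\gamma}$ are contained
in members of $|K_Y+\gamma|$. So Lemma \ref{lem:pseff} shows that
\[
p_1^*K_Y-\sum_j\Big(\frac{(x_j+y_j)^*\delta_j}{2(1+m_j)}+\frac{(x_j-y_j)^*\delta_j}{2(1-m_j)}\Big)
\]
is pseudo-effective.

The components of $D_{j,x}$ are conjugate, so the average of $y_j$ over a fibre of $p_1$ is $m_jx_j$
plus a constant. Put $w_j=1/(1-m_j^2)$ and $\delta=\sum w_j\delta_j$. Let $\nu$ be a curve class on
$Y$ that is a product of nef classes. Expanding the expression above and averaging the mixed terms,
we get
\[
p_1^*\Big(K_Y-2\sum\delta_j\Big)\cdot p_1^*\nu\ \geq\ (p_2^*\delta-p_1^*\delta)\cdot p_1^*\nu.
\]
Take $\nu=\delta^{n-1}h^{\dim Y-n}$, where $n=\sum n_j$ and $h$ is the pull-back of an ample class
on the dual of $\varpi(\hat B)$. Since $p_1^*h\equiv p_2^*h$ and $\deg p_2\geq\deg p_1$, the
right-hand side is non-negative by the Khovanskii--Teissier inequality. On the other hand, $\nu$ is
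a positive combination of the classes $\delta_j^{n_j-1}\cdot Z_j$, so the left-hand side is negative
by \eqref{eq:upper}. This contradiction proves Theorem \ref{thm:inv}.\qed

\section{Logarithmic forms and isotriviality}\label{sec:log}
For the sake of an induction, we allow an auxiliary finite group.

\begin{deff}
A \emph{symmetric datum} $(X,\hat A,H,\sigma)$ consists of a variety $X$ of general type and
dimension $n>0$, a subtorus $\hat A\subset\Pic^0X$ such that $a\colon X\to A$ is generically finite
onto its image, a finite group $H$ of automorphisms, and an automorphism $\sigma$ that normalizes
$H$, with $\sigma^2\in H$. We require that $H$ act trivially on $\hat A$, that $\sigma$ act as $-1$
on $\hat A$, and that $\sigma$ preserve every $H$-submodule of $H^0(2K_X)$.
\end{deff}

By semisimplicity, the last condition means that $\sigma$ acts on $H^0(2K_X)$ as an element of the
group algebra $\CC[H]$. Let $V=H^0(\Omega^1_A)$, and let $\theta\neq0$ be a canonical form coming
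from $\bigwedge^nV$. Then $\sigma^*\theta=(-1)^n\theta$. Since $\sigma$ fixes $\theta^2$, it fixes
all $H$-invariant bicanonical sections. Applying this to the sections
$\theta\cdot(\xi\wedge\bigwedge^{n-1}V)$, we see that
\begin{equation}\label{eq:minus}
\sigma^*\xi=-\xi\quad\text{for every $H$-invariant one-form }\xi.
\end{equation}

Let $\HH$ be the space of $H$-invariant holomorphic $(n-1)$-forms on which $\sigma$ acts as
$(-1)^{n-1}$. It contains the image of $\bigwedge^{n-1}V$. A divisor class $D$ defines a Hermitian
form $h_D(\xi,\xi')$, equal to $\int[D]\wedge\xi\wedge\bar\xi'$ up to a constant. This form is
semipositive if $D$ is pseudo-effective, and positive definite if $D$ is big. If $D$ is effective,
its kernel consists of the forms that vanish on all components of $D$.

Let $D_i$ be effective divisors with local equations $f_i$, whose classes are invariant under $H$
and $\sigma$. Let $\xi_i\in\HH$ satisfy $\sum h_{D_i}(\xi_i,\cdot)=0$ on $\HH$. Then
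$\sum[D_i]\wedge\xi_i=0$ in $H^1(\omega_X)$. So there is a meromorphic $n$-form $\Phi$ such that
\begin{equation}\label{eq:log}
\Phi-\sum d\log f_i\wedge\xi_i\quad\text{is locally holomorphic.}
\end{equation}

\subsection{The Euler characteristic}
\begin{prop}\label{prop:chi}
Let $(X,\hat A,H,\sigma)$ be a symmetric datum. Suppose that for general $\gamma\in\hat A$ there is
an $H$-invariant effective divisor $E_\gamma$ such that $K_X+\gamma-E_\gamma$ is effective and
$E_\gamma-\sigma^*E_\gamma\sim2\gamma$. Then $\chi(\omega_X)=1$.
\end{prop}
\begin{proof}
We may assume that $E_\gamma$ and $\sigma^*E_\gamma$ have no common component. The class
$E_\gamma-\gamma$ is fixed by $H$ and $\sigma$, and there are countably many such classes by
\eqref{eq:minus}. So it equals a fixed class $\Lambda_0$ for a dense set of $\gamma$. Fix
$0\neq m\in H^0(K_X-\Lambda_0)$. The bicanonical sections vanishing on $E_\gamma$ form an
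$H$-submodule, so they vanish on $\sigma^*E_\gamma$. Hence $sm$ vanishes on $\sigma^*E_\gamma$ for
every $s\in H^0(K_X-\gamma)$. It follows that the moving part $M$ of $|K_X+\gamma|$ is independent
of the general $\gamma$, and $\chi(\omega_X)=h^0(M)$.

The fixed divisor $F_\gamma$ of $|K_X+\gamma|$ is $H$-invariant, and
$\sigma^*F_\gamma=F_{-\gamma}$. Its limit $F_0$ along a general line through the origin is therefore
invariant under $H$ and $\sigma$. It is big by Lemma \ref{lem:pseff}. Let $f_0$ be its equation, and
put $U=H^0(M)f_0\subset H^0(K_X)$.

Given $\xi\in\HH$, choose $\xi'\in\HH$ with $h_M(\xi,\cdot)+h_{F_0}(\xi',\cdot)=0$. Apply
\eqref{eq:log} to a section $m_0$ of $M$ and to $f_0$, and set
$\nabla(mf_0)=mf_0(\Phi+d\log(m/m_0)\wedge\xi)$. This is a linear map $U\to H^0(2K_X)$ of the local
form
\[
\nabla(mf_0)=f_0\,dm\wedge\xi+m\,df_0\wedge\xi'+mf_0\,\psi,
\]
with $\psi$ holomorphic and independent of $m$. Maps of this form make up an affine space. By
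averaging, we may assume that $\nabla$ commutes with $H$ and that
$\sigma^*\nabla=(-1)^{n-1}\nabla\sigma^*$.

Let $\kappa\in\CC[H]$ act as $\sigma$ on $H^0(2K_X)$. Considering $\theta U$, we see that
$\kappa=(-1)^n\sigma^*$ on $U$. Therefore
$\sigma^*\nabla=\kappa\nabla=\nabla\kappa=(-1)^n\nabla\sigma^*$, and so $\nabla=0$. Thus
$d(m/m_0)\wedge\xi=0$ for all $m$ and all $\xi\in\HH$, which gives $h^0(M)=1$.
\end{proof}

\subsection{Isotriviality}
A \emph{block in $\hat A$} is a block $(\hat B,\tau)$ with $\hat B\subset\hat A$ and $\tau\in\hat A$.

\begin{prop}\label{prop:iso}
Let $(X,\hat A,H,\sigma)$ be a symmetric datum. The fibration $f\colon X\to Y$ of a proper block in
$\hat A$ is birationally isotrivial.
\end{prop}
\begin{proof}
We first check that
\begin{equation}\label{eq:var}
\kappa(X,K_X-N)\geq r+\Var f.
\end{equation}
By flattening and Kawamata's covering trick, there is a smooth model $f'\colon X'\to Y'$ of a
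generically finite base change of $f$ which is smooth at the generic point of every divisor not
contracted by $X'\to X$. At such points the saturated relative tangent sheaves of $f'$ and $f$
correspond, because the ramification divisors are vertical, and hence tangent to them. So
$K_{X'/Y'}$ is the pull-back of $K_X-N$ up to exceptional divisors. The fibres are of general type,
so they have good minimal models \cite{BCHM}. By \cite[Thm.~1.1]{Ka},
$\kappa(K_{X'/Y'})\geq r+\Var f'$. This proves \eqref{eq:var}.

Take $\theta=\theta_1\theta_2$, where $\theta_1\in H^0(N)$ is a non-zero form from $B$, and
$\theta_2\in H^0(K_X-N)$ comes from a general element of $\bigwedge^rV$. Let $D_3$ be the sum of the
common components of $\dv\theta_1$ and $\dv\theta_2$. For $i=1,2$, let $D_i$ be the sum of the other
components of $\dv\theta_i$. The components of $D_3$ are vertical. If one of them were not
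contracted by $a$, then $da$ would be injective on the relative tangent sheaf at its generic point,
and $\theta_2$ would not vanish there. So $D_3$ is contracted, and
$\bigwedge^{n-1}V\subset\ker h_{D_3}$.

Suppose that $\sum h_{D_i}(\xi_i,\cdot)=0$ on $\HH$. By averaging, we may take $\Phi$ in
\eqref{eq:log} to be $H$-invariant, with $\sigma^*\Phi=(-1)^{n-1}\Phi$. Then $\theta\Phi$ is an
$H$-invariant bicanonical section that is odd for $\sigma$. So $\Phi=0$, and taking residues gives
$\xi_i\in\ker h_{D_i}$ for each $i$. Equivalently, the map
\[
\HH\longrightarrow\bigoplus_{i=1}^3\HH/\ker h_{D_i}
\]
is surjective. Hence each $\xi\in\bigwedge^{n-1}V$ can be written as $\xi=\xi_1+\xi_2$, with
$\xi_1\in\ker h_N$ and $\xi_2\in\ker h_{K_X-N}$.

View these forms as rational vector fields, by dividing by $\theta$. By \eqref{eq:N} and Lemma
\ref{lem:pseff}, $\xi_1$ is in the kernel of the Hermitian form of an ample class from $B$. So
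$\xi_1$ is tangent to the fibres of $f$, and the fields $\xi_2$ generically span a space of
dimension at least $\dim Y$. The forms $\xi_2$ vanish on all members of the systems $|l(K_X-N)|$, so
these fields are tangent to the fibres of the Iitaka map of $K_X-N$. Thus $\kappa(K_X-N)\leq r$, and
$\Var f=0$ by \eqref{eq:var}.
\end{proof}

Let $S$ be the general fibre of $f$. The birational maps from $S$ to the fibres of $f$ form a torsor
under the finite group $\Bir S$, over an open subset of $Y$. Let $Z$ be a smooth projective model of
one of its components, and $G\subset\Bir S$ the stabilizer of that component. Then $X$ is birational
to $(Z\times S)/G$, and $G$ acts faithfully on both factors. Every automorphism $h$ of $X$
preserving $f$ lifts to a product automorphism $(z,s)\mapsto(hzh_2^{-1},h_2s)$, for a suitable
$h_2\in\Bir S$.

Let $H_1\supset G$ be the group induced on $Z$ by all lifts of elements of $H$. Let $\sigma_1$ be
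induced by a lift of $\sigma$, and let $\hat A_1$ be the image of $\hat A$ in $\Pic^0Z$.

\begin{prop}\label{prop:descent}
$(Z,\hat A_1,H_1,\sigma_1)$ is a symmetric datum. If $H$ is trivial or $\chi(\omega_X)=1$, then
$\chi(\omega_Z)=1$.
\end{prop}
\begin{proof}
For the first assertion, only the condition on $H^0(2K_Z)$ needs proof. An $r$-form from $A$ gives a
non-zero $G$-invariant $\theta_S\in H^0(K_S)$. Its reduced divisor $R$ is big, and we may assume that
it has normal crossings. Write $R\sim_{\mathbb Q}(1-\varepsilon)R+\varepsilon(\text{ample}+
\text{effective})$ equivariantly. Nadel vanishing then gives a non-zero equivariant subsheaf of
$\omega_S(R)$ whose $\Pic^0$-twists have no higher cohomology. Push it forward by a $G$-invariant
morphism to an abelian variety, generically finite onto its image, which the forms from $A$ provide.
Each isotypic component is non-zero and M-regular. So $H^0(K_S+R)$ contains every irreducible
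representation of $G$.

We claim that every $G$-invariant element $s$ of $H^0(2K_Z)\otimes\theta_SH^0(K_S+R)$ is regular on
$X$. Let $v$ be the valuation of a prime divisor of $X$, extended to $\CC(Z\times S)$. If $v$ is
trivial on $\CC(Z)$ or on $\CC(S)$, its inertia group is trivial, and $s$ is regular along $v$.
Otherwise, measure the orders of forms against logarithmic volume forms. Sections of $2K_Z$ have
positive order, and sections of $K_S+R$ have non-negative order. The form $\theta_S$ has order at
least $1$, because it descends to a smooth model of $S/G$ and $v$ takes integer values on
$\CC(S/G)$. Logarithmic forms pull back to logarithmic forms, so $s$ has order greater than $1$.
This order is an integer, hence at least $2$, which proves the claim.

Let $s_1$ lie in an irreducible $G$-submodule of $H^0(2K_Z)$. Then $s_1$ is a contraction of an
invariant tensor $s$ as in the claim. Since $\sigma^*s\in\CC[H]s$, we get
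$\sigma_1^*s_1\in\CC[H_1]s_1$. So the datum is symmetric.

We now verify the hypothesis of Proposition \ref{prop:chi}. Let $\hat B^+$ be the identity component
of $(\Pic^0Y)^H$. It maps onto the identity component of $(\Pic^0Z)^{H_1}$, which contains
$\hat A_1$ and in particular $\tau|_Z$. So the restriction of $\tau+\hat B^+$ to $Z$ contains
$\hat A_1$. For $\gamma\in\tau+\hat B^+$, take $0\neq\eta\in H^0(N+\gamma)$. Such forms come from
$H^0(K_Z+\gamma)$, and their divisors on $Z$ are $G$-invariant. If $H$ is trivial, take
$E_\gamma=\dv_Z\eta$.

If $\chi(\omega_X)=1$, there is $0\neq\omega\in H^0(K_X-\gamma)$ with $H$-invariant divisor, obtained
as a limit from general $H$-invariant twists. The section $\sigma^*(\eta\theta_2\omega)$ is a
combination of $H$-translates of $\eta\theta_2\omega$. So it equals $\eta'\theta_2\omega$ for some
$\eta'\in H^0(N+\gamma)$, and
\[
\eta'/\sigma^*\eta=\pm\,\sigma^*\omega/\omega.
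\]
The left-hand side is a meromorphic section of $2\gamma$ on $Z$. The right-hand side shows that its
divisor is $H_1$-invariant and changes sign under $\sigma_1$. Take $E_\gamma$ to be the positive part
of this divisor.
\end{proof}

\subsection{Varieties without proper blocks}
\begin{prop}\label{prop:end}
Let $(X,\hat A,H,\sigma)$ be a symmetric datum with no proper block in $\hat A$. Suppose that $H$ is
trivial or that $\chi(\omega_X)=1$. Then $X$ is of genus two type, and satisfies (a) or (b) of
Theorem \ref{A}. It satisfies (a) if $a$ is not surjective.
\end{prop}
\begin{proof}
By Lemma \ref{lem:block}, $a_*\omega_X=\O_A\oplus\F$ if $a$ is surjective, and $a_*\omega_X=\F$
otherwise, with $\F$ M-regular. As $X$ is of general type, $\F\neq0$. If $H$ is trivial, Proposition
\ref{prop:chi} applies with $E_\gamma\in|K_X+\gamma|$. So $\chi(\omega_X)=1$ in all cases, and
$\hat A$ is split.

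The divisor $\Y^{\hat A}$ is $H$-invariant, and the class of its fibre over $x$ determines $a(x)$.
So $a$ is $H$-invariant. Since $\F$ is CGG and $\chi(\F)=1$, the group $H$ acts on $\F$ by a
character. But $a_*\omega_X$ contains every irreducible representation of $H$, so $|H|\leq2$.

If $H$ is trivial, $\sigma$ acts trivially on $H^0(2K_X)$. If $H=\{1,h\}$, take a
$\sigma$-eigenvector $0\neq\omega\in H^0(\F)$. Then $h^*\omega=-\omega$. Since $\omega^2$ is
$H$-invariant, $\sigma^*\omega=\pm\omega$. Considering $\theta\omega$, we see that $\sigma$ acts as
$\pm1$ on the $h$-odd part of $H^0(2K_X)$, which is non-zero. So $\sigma$ or $\sigma h$ acts
trivially on $H^0(2K_X)$, and it is an involution. It acts as $-1$ on $\Pic^0X$, by \eqref{eq:minus}
for the trivial group. Thus $X$ is of genus two type.

Suppose that $a$ is not surjective. Then $\F$ is a torsion sheaf, so $W_{\hat A}\neq\emptyset$. Let
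$T$ be a component of it, of codimension $e$. As $a(X)$ is not invariant under a subtorus, the
general fibre of $p_T$ has dimension at most $e-1$. By \eqref{eq:betti}, it has dimension exactly
$e-1$, and $T$ defines a proper block unless it is a point. So $W_{\hat A}$ is finite and
$n=\dim A-1$. Now \eqref{eq:betti} gives $W_{\hat A}=\{0\}$ and $\mu=1$. The Koszul resolution gives
$q(X)=h^{n-1}(\omega_X)=\dim A$. So $X$ is primitive, with $q(X)>n$ and $\chi(\omega_X)=1$. Such a
variety is birational to a theta divisor \cite[Prop.~3.1]{BLNP}, a characterization that goes back
to Hacon--Pardini \cite{HP}.
\end{proof}

\section{Varieties with non-birational bicanonical map}
\begin{prop}\label{prop:fibration}
Let $X$ be a m.A.d.\ variety of general type, $\sigma$ a non-trivial involution of $X$, and $\hat P$
the identity component of $(\Pic^0X)^\sigma$. Suppose that the map given by $|2K_X+\alpha|$ factors
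through $\sigma$, for some $\alpha\in\hat P$. Then $X$ has a fibration as in Theorem \ref{A}, and
$\alpha$ is trivial on its general fibre $Z$. If the image of $Z$ in $\Alb X$ is not a translate of
a subtorus, then $Z$ is birational to a theta divisor and $\Pic^0X\to\Pic^0Z$ is onto.
\end{prop}
\begin{proof}
Choose a $\sigma$-invariant morphism $p\colon X\to B$ with $p^*\hat B=\hat P$. By Kawamata--Viehweg
vanishing on the canonical model of $X$, the twists of $p_*\omega_X^2$ by $\hat B$ have no higher
cohomology. So each non-zero eigensheaf of $\sigma$ has sections after any twist, and there can be
only one. Hence $\sigma$ preserves each connected component $X_0$ of a general fibre of $p$, and acts
as a scalar on $H^0(2K_{X_0})$. In particular $\dim X_0>0$. If $\hat A$ is the image of $\Pic^0X$ in
$\Pic^0X_0$, then $(X_0,\hat A,\{1\},\sigma)$ is a symmetric datum.

As long as there is a proper block, apply Propositions \ref{prop:iso} and \ref{prop:descent}. Each
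step replaces $(Z\times S)/G$ by $Z$, the general fibre of its projection to $S/G$. The dimension
drops, so we arrive at a datum to which Proposition \ref{prop:end} applies.

The fibrations obtained on $Z$ are invariant under $H_1\supset G$, so they induce fibrations on
$(Z\times S)/G$. They are constructed canonically from finitely many subtori of $\Pic^0X$. We may
carry out the construction on a component of the geometric generic fibre of $p$. These subtori are
defined over $\CC$, so the resulting fibration is Galois invariant, and it descends to a rational
fibration of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If such a fibration exists, $|2K_X|$ restricts to a subsystem of $|2K_Z|$, so it is not birational.
The other assertions follow from Theorem \ref{thm:inv} and Proposition \ref{prop:fibration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The condition is sufficient, by restriction to $\Theta$. Conversely, suppose that $|2K_X+\alpha|$ is
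not birational. The variety $X$ is m.A.d.\ and of general type \cite[\S3]{La}, and
$\alb_*\omega_X$ is M-regular. Choose a maximal proper subfield of finite index in $\CC(X)$ that
contains the function field of the image, and define $\Omega$ as before.

We use the notation of \S\ref{sub:choice}, with $Y=X$ and $\L=\omega_X$. The products
$H^0(K_X+\gamma)\cdot H^0(K_X+\alpha-\gamma)$ show that
$\mathrm{ev}_y=\lambda(\gamma)\mathrm{ev}_x$ and that $D_x+\iota_\alpha D_x$ is constant on
$\Omega$, where $\iota_\alpha(\gamma)=\alpha-\gamma$. If no index were active, then $\lambda$ would
be constant and $\alb(x)=\alb(y)$. This is impossible, because $\alb_*\omega_X$ is CGG.

Let $j$ be active. The proof of Lemma \ref{lem:fibre} applies, since there are no summands other
than the M-regular part. The variety $c(Z)$ is not invariant under a subtorus, because $\alb(X)$ is
not. So $W_{\hat C}$ has a component $T'$, and Lemma \ref{lem:mu1} applies with $S=p_{T'}(Z)$. It
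gives $\mu=1$, so $D_{j,x}$ is irreducible. Hence $D_{j,y}$ equals $D_{j,x}$ or
$\iota_\alpha D_{j,x}$, and $|\Omega|=2$ by \eqref{eq:prim}.

Let $\sigma$ be the resulting involution. Taking classes, we see that $\sigma^*$ acts as $-1$ on
$g_j(\Pic^0X)$ for active $j$, and trivially on the other factors. Since
$D_{\sigma x}=\sigma^*(D_x)$, we get $\iota_\alpha D_{j,x}=\iota D_{j,x}$ for active $j$. So
$g_j(\alpha)=0$, and Proposition \ref{prop:fibration} applies.

The variety $\alb(X)$ is not covered by translates of subtori. So the fibres are birational to theta
divisors, and their Picard varieties are quotients of $\Pic^0X$. There are countably many such
quotients and polarizations. The fibration is therefore isotrivial, and $X$ is birational to some
$(Y\times\Theta)/G$ with $G$ acting faithfully on $\Theta$. The group $G$ fixes the one-forms of
$\Theta$, since they come from $X$. So it acts by translations preserving $\Theta$, and it is
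trivial. The class $\alpha$ is trivial on $\Theta$, so it comes from $Y$. The assertions on the
indices follow from the K\"unneth formula.
\end{proof}

\begin{ex}\label{ex}
The fibres in Theorem \ref{A} cannot always be taken primitive. Let $C$ be a curve of genus $2$, and
$D\to D'$ a connected \'etale double cover of a curve of genus at least $3$. Put
$X=(C\times C\times D)/(\mathbb Z/2)$, where the involution exchanges the two copies of $C$. This is
a non-primitive m.A.d.\ threefold of general type. It is fibred over $D'$ by copies of $C\times C$,
so its bicanonical map is not birational.

Suppose that $X$ were fibred by primitive varieties with non-birational bicanonical map. Such a
fibre cannot dominate $D'$, and $C\times C$ is not primitive. So the fibres would be curves of genus
$2$ moving in $C\times C$, and they would form one of its two rulings. But the monodromy over $D'$
exchanges the rulings.
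\end{ex}

\end{document}
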